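\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,mathrsfs,amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

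\title[Tensor networks for Chern insulators]{Exact tensor networks for Chern insulators and bulk-edge correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct weakly interacting Chern insulators, with exponentially decaying interactions and a uniform spectral gap, whose ground states are exact projected entangled pair states of bounded bond dimension. The tensors depend on the site. We also show that the interaction is needed: the no-go theorems for free chiral tensor networks and for flat Chern bands hold for every exponentially localized Fermi projection, with no periodicity or ergodicity. This is nearly optimal, since free chiral networks exist with correlations of order $e^{-\mu t/\log^2t}$ at distance $t$.
\end{abstract}

\maketitle
\tableofcontents

\section{Motivation and main results}

A projected entangled pair state (PEPS) is a many-body vector obtained by contracting one tensor per lattice site. Many gapped phases contain such a state. It is a long-standing question whether a PEPS of bounded bond dimension can be the gapped ground state of a short-range Hamiltonian in a \emph{chiral} phase, the simplest of which is the Chern insulator; see the review \cite{CPSV}.

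Chiral PEPS were found in \cite{DR,WTSC}, but their correlations decay like a power of the distance. Dubail and Read \cite{DR} proved that translation-invariant free fermions cannot avoid long-range correlations, and Read \cite{Read} extended this to the other symmetry classes. A related theorem \cite{CMST} excludes flat Chern bands for periodic hopping of finite range. These proofs rest on the algebra of polynomials in the Bloch variables. Without periodicity, the closest result known to us is that of Kapustin and Fidkowski \cite{KF}, which requires commuting local projectors. Interacting chiral PEPS also display long-range tails \cite{YWTSC,PCS}, and the obstruction has often been expected to survive interactions; see \cite{LM,LLMS} for related obstructions.

We show that it does not survive when the tensors may depend on the site, and that for free fermions it holds without any symmetry. For the second statement we use a complex translation and bulk-edge correspondence, as do Barbaroux, Cornean, Le Treust, Raymond and Stockmeyer \cite{BCLRS}. They consider Dirac operators on a half-plane with a family of boundary conditions indexed by $\gamma\in(0,+\infty)$. A complex translation in the momentum variable along the edge controls the Green's function, and gives bulk-edge correspondence for every $\gamma$, with constants which degenerate at the ends of the family. We attach a similar family to an entanglement cut. Bulk-edge correspondence for all $\gamma$ then forces a lower bound on the Schmidt rank.

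\subsection{Main results}

We begin with the one-particle setting, in $\ell^2(\Z^2,\C^\nu)$.

\begin{notation}
Let $\omega$ be non-decreasing and subadditive on $[0,+\infty)$, with $\omega(0)=0$. The operators $T$ whose kernel satisfies
\[
\|T\|_\omega:=\sum_{z\in\Z^2}e^{\omega(|z|)}\sup_{x}|T(x+z,x)|<\infty
\]
form a Banach $*$-algebra $\mathscr A_\omega$. We call $T$ \emph{exponentially localized} if $T\in\mathscr A_{\mu t}$ for some $\mu>0$, where $\mu t$ stands for the weight $t\mapsto\mu t$. Projections are orthogonal, and $P^\perp=1-P$. The position operators are $X_1,X_2$.
\end{notation}

For a projection $P$ whose kernel decays faster than any power of $|x-y|$, and functions $f_0,f_1,f_2$ on $\Z^2$, we set
\begin{equation}\label{eq.chern}
\begin{split}
\mathcal C_P(f_0,f_1,f_2)&:=2\pi i\Tr\big(f_0P\,[[P,f_1],[P,f_2]]\big),\\
\Ch(P)&:=\mathcal C_P(1,\1_{x_1\geq a_1},\1_{x_2\geq a_2}).
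\end{split}
\end{equation}
The Chern number $\Ch(P)$ does not depend on $a\in\Z^2$. Up to a universal sign, it is the Fredholm index of $PuP$ on $\Ran P$, where $u(x)=e^{i\arg(x_1+ix_2)}$; see \cite{ASS,EGS}. In particular it is an integer, and it is unchanged if $P$ moves by less than $1/3$ in operator norm.

The \emph{Fermi state} of $P$ is the gauge-invariant quasi-free state with $\langle c_y^*c_x\rangle=P(x,y)$. We write $\Gamma(T)$ and $\dd\Gamma(T)$ for the multiplicative and additive second quantizations. If $T$ commutes with the translations by $L\Z^2$, its periodization
\[
T^L(x,y):=\sum_{a\in L\Z^2}T(x,y+a)
\]
acts on the torus $\T_L=(\Z/L\Z)^2$. The map $T\mapsto T^L$ preserves products and adjoints.

We use the standard graded formalism for fermionic tensor networks \cite{BWHV}. A network is a finite graph whose edges carry $\Z_2$-graded spaces and whose vertices carry tensors of definite parity. Its contraction is a vector in the graded product of the open edges. Up to a global sign, this vector depends neither on the order of contraction nor on the drawing of the graph. A \emph{PEPS of bond dimension at most $D$} is the contraction of a network with one tensor at each site of a box or torus, one edge of dimension at most $D$ on each nearest-neighbor bond, and one open edge per site carrying the Fock space of that site. A state on $\Z^2$ is called a PEPS if it is the limit, on local observables, of normalized PEPS with bounded $D$ on growing boxes or tori.

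Our first result provides a gapped chiral PEPS.

\begin{theorem}\label{thm.main}
There exist $\mu_0>0$ and a $24\Z^2$-periodic, exponentially localized projection $P_0$ on $\ell^2(\Z^2)$, with $|\Ch(P_0)|=1$, which have the following property. For every $\varepsilon\in(0,1/2)$ there is $D<\infty$ such that, on every torus of side $L=24\cdot2^n$, $n\geq1$, one can find a Hamiltonian
\[
H_L=\dd\Gamma(1-2P_0^L)+\sum_{\emptyset\neq I\subset\T_L}\Phi_L(I)
\]
satisfying the three statements below.

\noindent{\rm (i)} Each $\Phi_L(I)$ is self-adjoint, supported in $I$ and conserves the particle number, and
\[
\sup_x\sum_{I\ni x}\|\Phi_L(I)\|\,e^{|I|+\mu_0\diam I}\leq\varepsilon .
\]

\noindent{\rm (ii)} $H_L$ has a unique ground state in Fock space, with a gap of at least $1-\varepsilon$. This remains true along a continuous path of Hamiltonians which obey {\rm (i)} and join $H_L$ to $\dd\Gamma(1-2P_0^L)$.

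\noindent{\rm (iii)} The ground state of $H_L$ is a PEPS of bond dimension at most $D$.
\end{theorem}

\begin{remark}
Statement (ii) is the usual meaning of being in the phase of the Chern insulator $P_0$. By (i), (ii) and the clustering theorem for unique gapped ground states of exponentially decaying interactions \cite{HK}, these PEPS have a correlation length bounded uniformly in $L$.
\end{remark}

Our second result concerns free fermions. For a finite set $\Lambda$ we put
\[
r_\Lambda(P):=\rank\big((1-\1_\Lambda)P\,\1_\Lambda\big).
\]
This is the number of eigenvalues of $\1_\Lambda P\1_\Lambda$ in $(0,1)$. Hence the reduced density matrix of the Fermi state in $\Lambda$ has rank $2^{r_\Lambda(P)}$.

\begin{theorem}\label{thm.rank}
Let $P$ be a projection on $\ell^2(\Z^2,\C^\nu)$ with $\|P\|_{\mu t}\leq K$. There exist $c,L_0>0$, depending only on $\nu,\mu,K$, such that every square $\Lambda$ of side $L\geq L_0$ satisfies
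\[
r_\Lambda(P)\geq c\,|\Ch(P)|\,L\sqrt{\log L}\,.
\]
\end{theorem}

\begin{corollary}\label{cor.nogo}
An exponentially localized projection $P$ has $\Ch(P)=0$ in each of the following cases:

\noindent{\rm (i)} its Fermi state is a PEPS, with Gaussian tensors or not;

\noindent{\rm (ii)} $\Ran P$ is an eigenspace of a bounded self-adjoint operator of finite range;

\noindent{\rm (iii)} $\Ran P$ is the closed span of functions whose supports have uniformly bounded diameter.

\noindent In particular, the eigenprojection of an isolated eigenvalue of any bounded self-adjoint operator of finite range has zero Chern number.
\end{corollary}

The last result shows that there is little room in the decay assumption.

\begin{theorem}\label{thm.free}
There exist $C,\mu>0$ and a projection $P$ on $\ell^2(\Z^2)$, with $|\Ch(P)|=1$, whose Fermi state is a PEPS and which satisfies
\[
|P(x,y)|\leq C\exp\Big(-\frac{\mu\,|x-y|}{\log^2(9+|x-y|)}\Big).
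\]
\end{theorem}

\begin{remark}[What remains open?]
The tensors in Theorems \ref{thm.main} and \ref{thm.free} depend on the site, and the Hamiltonians $H_L$ have exponential tails. We do not know whether Theorem \ref{thm.main} holds with one tensor repeated at every site, or with a Hamiltonian of strictly finite range.
\end{remark}

\subsection{The bulk-edge correspondence at an entanglement cut}

Let us describe the proof of Theorem \ref{thm.rank}. We multiply all functions in $\Ran P$ by $\gamma=e^s$ inside $\Lambda$. This creates an interface along $\partial\Lambda$, which decouples the two sides as $\gamma\to+\infty$. For every $\gamma$, the sum of the local Chern marker over $\Lambda$ equals an edge term. The latter is bounded by the fluctuation of the charge in $\Lambda$ times a fluctuation of the position near the interface.

The charge variance has integral at most $r_\Lambda(P)$ over all $s\geq0$. The position variance is essentially a second derivative with respect to an imaginary momentum, so its average over small complex translations is at most $C(1+s)r_\Lambda(P)$. The divergence of $\int\dd s/(1+s)$ produces the logarithm.

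The constructions use an exact splitting of a Landau level into a Landau level with a four times weaker field and an atomic band. At scale $2^j$, exponential accuracy requires of the order of $2^j$ wires per cell, so all scales load the lattice bonds equally. Keeping $2^j/j^2$ wires makes the total load finite and gives Theorem \ref{thm.free}. The discarded wires are rarely occupied. A non-Gaussian network can therefore replace them by the binary addresses of a few particles, and this gives Theorem \ref{thm.main}.

Several ingredients come from earlier work. Chern insulators were renormalized onto coarser copies of themselves in \cite{SM}, and wavelets were used for entanglement renormalization in \cite{EW}. The fact that a two-dimensional hierarchical network fits into a PEPS is due to \cite{BKE}. Our reference band is that of Kapit and Mueller \cite{KM}, and the factorization into triangular steps is the lifting scheme of \cite{Sw}.

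\subsection{Structure of the paper}

Section \ref{sec.rank} proves Theorem \ref{thm.rank} and Corollary \ref{cor.nogo}. Section \ref{sec.landau} defines $P_0$ and its multiscale truncations. Section \ref{sec.free} turns these into networks and proves Theorem \ref{thm.free}. The interaction is introduced in Section \ref{sec.int}, where Theorem \ref{thm.main} is proved. The appendix contains a packing lemma and a commutator estimate.

\section{The Schmidt rank for exponentially localized projections}\label{sec.rank}

In this section $\Lambda=\{1,\dots,L\}^2$, $\chi=\1_\Lambda$ and $r=r_\Lambda(P)$. Constants depend only on $\nu,\mu,K$, so the position of the square plays no role. We recall that the projection onto the range of a bounded idempotent $E$ is
\begin{equation}\label{eq.KS}
E(E+E^*-1)^{-1}.
\end{equation}

\subsection{The complex translation}

For small $\theta\in\R^2$, the kernel $e^{\theta\cdot(x-y)}P(x,y)$ defines an idempotent $E_\theta$. Let $P_\theta$ be the projection onto its range, and let $T_\theta=\chi P_\theta\chi$, viewed as a matrix on $\ell^2(\Lambda,\C^\nu)$.

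\begin{lemma}\label{lem.theta}
There is $\kappa>0$ such that $\theta\mapsto P_\theta$ is smooth and bounded from $\{|\theta|\leq\kappa\}$ to $\mathscr A_{\mu t/2}$, with $\Ch(P_\theta)=\Ch(P)$. The number $r_1=\dim\ker(1-T_\theta)$ does not depend on $\theta$, and $T_\theta$ has exactly $r$ eigenvalues in $(0,1)$.
\end{lemma}

\begin{proof}
The map $\theta\mapsto E_\theta\in\mathscr A_{\mu t/2}$ is smooth near $0$. At $\theta=0$ the operator $E_\theta+E_\theta^*-1=2P-1$ is its own inverse. A Neumann series in \eqref{eq.KS} gives the first claim, and the Chern number is constant by continuity.

Let $v$ be supported in $\Lambda$. Then $T_\theta v=v$ means $E_\theta v=v$, that is, $e^{-\theta\cdot X}v\in\Ran P$. Similarly, $T_\theta v=0$ means $E_\theta^*v=0$, that is, $e^{\theta\cdot X}v\in\ker P$. The multiplicities of $1$ and $0$ are thus independent of $\theta$.
\end{proof}

\subsection{The family of interfaces}

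For $s\geq0$, let $Q=Q_{s,\theta}$ be the projection onto $e^{s\chi}\Ran P_\theta$, and let $A=Q-P_\theta$. With $b=e^{2s}-1$ we have
\[
Q=e^{s\chi}\big(P_\theta-b\,P_\theta\chi(1+bT_\theta)^{-1}\chi P_\theta\big)e^{s\chi}.
\]
Hence $Q$ is exponentially localized and smooth in $(s,\theta)$. The kernels of $A$, of $[Q,\chi]$ and of their derivatives decay exponentially in each variable separately. Every trace involving $Q$ below contains one of these factors or $\chi$. This justifies cyclic permutations and differentiation under the trace, also in the presence of $X_k$.

Let $v_1,\dots,v_r$ be orthonormal eigenvectors of $T_\theta$ with eigenvalues $\lambda_i\in(0,1)$. Write
\[
P_\theta v_i=\lambda_iv_i+\sqrt{\lambda_i(1-\lambda_i)}\,v_i',
\]
where the $v_i'$ are orthonormal and vanish on $\Lambda$. The planes spanned by $v_i,v_i'$ are invariant under $P_\theta$ and $\chi$. On their orthogonal complement these two projections commute, and $Q=P_\theta$. In the $i$-th plane, $Q$ projects onto $e^s\sqrt{\lambda_i}\,v_i+\sqrt{1-\lambda_i}\,v_i'$. It follows that
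\begin{equation}\label{eq.ranks}
\|A\|\leq1,\qquad \rank A\leq2r,\qquad\rank[Q,\chi]\leq2r,\qquad \rank(P_\theta^\perp\chi P_\theta)=r .
\end{equation}

Fix a smooth probability density $\rho$ with compact support in $\{|\theta|<\kappa\}$, and denote by $\langle\cdot\rangle$ the average in $\theta$ against $\rho$. We set
\[
\mathcal J:=\|[X_1,A]\|_{\HS}^2+\|[X_2,A]\|_{\HS}^2 .
\]

\begin{proposition}\label{prop.sum}
We have
\begin{equation}\label{eq.sum}
\int_0^\infty\big\langle\|[Q,\chi]\|_{\HS}^2\big\rangle\,\dd s\leq r
\qquad\text{and}\qquad
\langle\mathcal J\rangle\leq C(1+s)\,r\quad\text{for all }s\geq0 .
\end{equation}
\end{proposition}

\begin{proof}
Put $\lambda_i(s)=\langle v_i,Qv_i\rangle=e^{2s}\lambda_i/(1-\lambda_i+e^{2s}\lambda_i)$. Then
\[
\|[Q,\chi]\|_{\HS}^2=2\sum_{i=1}^r\lambda_i(s)(1-\lambda_i(s))=\partial_s\sum_{i=1}^r\lambda_i(s),
\]
which gives the first estimate. For the second one we introduce the smooth function
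\[
\mathcal F(s,\theta):=\tfrac12\log\det(1+bT_\theta)-s\,r_1=\tfrac12\sum_{i=1}^r\log(1-\lambda_i+e^{2s}\lambda_i).
\]
It satisfies $0\leq\mathcal F\leq sr$ and $\partial_s\mathcal F=\Tr(\chi Q)-r_1$.

The idempotent $E=e^{s\chi}E_\theta e^{-s\chi}$ has the same range as $Q$, and $\partial_{\theta_k}E=[X_k,E]$. We differentiate $Q^\perp E=0$ and multiply by $Q$ on the right. This gives $(\partial_{\theta_k}Q)Q=Q^\perp X_kQ$. Adding the adjoint, and arguing in the same way for $s$, we find
\[
\partial_{\theta_k}Q=[[X_k,Q],Q],\qquad\partial_sQ=[[\chi,Q],Q].
\]
Therefore $\partial_{\theta_k}\Tr(\chi Q)=\Tr([X_k,Q][Q,\chi])=\partial_s\Tr(X_kA)$. Since $\mathcal F$ and $A$ vanish at $s=0$, we obtain $\partial_{\theta_k}\mathcal F=\Tr(X_kA)$. One more derivative yields
\[
\begin{split}
\partial_{\theta_k}^2\mathcal F
&=\Tr\big(X_k[[X_k,A],Q]\big)+\Tr\big(X_k[[X_k,P_\theta],A]\big)\\
&=\|[X_k,A]\|_{\HS}^2+2\Tr\big(A\,[[P_\theta,X_k],X_k]\big).
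\end{split}
\]
The last trace is $O(r)$ by \eqref{eq.ranks} and Lemma \ref{lem.theta}. Thus $\mathcal J\leq\Delta_\theta\mathcal F+Cr$. Finally, $\langle\Delta_\theta\mathcal F\rangle=\int\mathcal F\,\Delta\rho\,\dd\theta\leq Csr$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.rank}}

Let $g_k=\sum_{a=1}^L\1_{x_k\geq a}$. We have $0\leq g_k\leq L$ and $|g_k(x)-g_k(y)|\leq|x_k-y_k|$. Hence
\begin{equation}\label{eq.g}
\|[P_\theta,g_k]\|\leq C,\qquad\|[A,g_k]\|_{\HS}^2\leq\mathcal J,\qquad\rank[A,g_k]\leq4r .
\end{equation}
Since $Q[[Q,f_1],[Q,f_2]]=[Qf_1Q,Qf_2Q]$ and $\chi$ has finite rank, cyclicity of the trace gives the bulk-edge identity
\begin{equation}\label{eq.be}
\mathcal C_Q(\chi,g_1,g_2)=\mathcal C_Q(g_1,g_2,\chi);
\end{equation}
compare \cite[Appendix C]{Kit}.

\medskip
\noindent\textbf{The bulk side.}
Put $f(x,a)=\mathcal C_{P_\theta}(\1_{\{x\}},\1_{x_1\geq a_1},\1_{x_2\geq a_2})$. This is a sum over triangles with a vertex at $x$ which straddle both steps. Thus $|f(x,a)|\leq Ce^{-c|x-a|}$. Moreover $\sum_xf(x,a)=\Ch(P)$, so that $|\Ch(P)|\leq C$ and
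\[
\mathcal C_{P_\theta}(\chi,g_1,g_2)=\sum_{a\in\Lambda}\sum_{x\in\Lambda}f(x,a)=L^2\Ch(P)+O(L).
\]
We now insert $Q=P_\theta+A$ in the left side of \eqref{eq.be} and use \eqref{eq.g}. The term $\Tr(\chi A[[P_\theta,g_1],[P_\theta,g_2]])$ is $O(r)$. The terms with one factor $[A,g_k]$ are $O(\sqrt{r\mathcal J})$, and those with two are $O(\mathcal J)$. Hence
\[
|\mathcal C_Q(\chi,g_1,g_2)-L^2\Ch(P)|\leq C(L+r+\mathcal J).
\]

\noindent\textbf{The edge side.}
By \eqref{eq.ranks}, the trace norm of $[Q,\chi]$ is at most $\sqrt{2r}\,\|[Q,\chi]\|_{\HS}$. Splitting $[Q,g_2]=[P_\theta,g_2]+[A,g_2]$, we get
\[
|\mathcal C_Q(g_1,g_2,\chi)|\leq CL\,(r+\mathcal J)^{1/2}\,\|[Q,\chi]\|_{\HS}.
\]

\noindent\textbf{Conclusion.}
We average in $\theta$. The Cauchy--Schwarz inequality and Proposition \ref{prop.sum} give
\[
|\Ch(P)|L^2\leq C\big(L+(1+s)r\big)+CL\big((1+s)r\big)^{1/2}\big\langle\|[Q,\chi]\|_{\HS}^2\big\rangle^{1/2}.
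\]
We may assume that $|\Ch(P)|\geq1$ and $r\leq L^{3/2}$. For $s\leq L^{1/4}$ and large $L$, the first term on the right is at most $L^2/2$. Therefore
\[
\frac{\Ch(P)^2L^2}{1+s}\leq Cr\,\big\langle\|[Q,\chi]\|_{\HS}^2\big\rangle,\qquad0\leq s\leq L^{1/4}.
\]
Integration in $s$ and \eqref{eq.sum} lead to $\Ch(P)^2L^2\log L\leq Cr^2$. \qed

\subsection{Proof of Corollary \ref{cor.nogo}}

It suffices to check that $r=O(L)$ in each case.

In case (i), cutting the $4L$ bonds which leave $\Lambda$ shows that the reduced density matrix of a PEPS has rank at most $D^{4L}$. This bound passes to limits, so $2^r\leq D^{4L}$.

In case (ii), let $H$ be the operator. If $\psi\in\Ran P$ and $[H,\chi]\psi=0$, then $\chi\psi\in\Ran P$. By \eqref{eq.ranks}, $r=\rank(P^\perp\chi P)\leq\rank[H,\chi]=O(L)$.

In case (iii), let $R$ bound the diameters. Let $\Pi_x$ project onto the elements of $\Ran P$ supported in the ball of radius $R$ around $x$. The operator $\sum_x\Pi_x$ is bounded, has finite range, and its kernel is $\Ran P^\perp$. We apply the previous bound to $P^\perp$, which has the same $r$.

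The last assertion follows from (ii). Indeed, the spectral projection of an isolated part of the spectrum of an exponentially localized self-adjoint operator is exponentially localized, by the Combes--Thomas estimate \cite{CT} and the Riesz formula. \qed

\section{The lattice Landau level and its truncations}\label{sec.landau}

From now on $\nu=1$, and we identify $\Z^2$ with $\Z[i]\subset\C$. For $\beta>0$, let $\mathscr O_\beta$ be the space of functions $f(z)e^{-\beta|z|^2/2}$ with $f$ entire. The lowest Landau level is $\mathscr L_\beta=\mathscr O_\beta\cap L^2(\C)$. Both spaces are preserved by the magnetic translations
\[
(\tau_a^\beta F)(z)=e^{i\beta\Im(\bar az)}F(z-a).
\]
Cauchy's formula at $a=0$, followed by a magnetic translation, gives
\begin{equation}\label{eq.mean}
\sup_{|z-a|\leq1/4}|F(z)|^2\leq C_\beta\int_{1/3<|z-a|<1/2}|F|^2,\qquad F\in\mathscr O_\beta,\quad a\in\C .
\end{equation}
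Let $\sigma$ be the Weierstrass function of $\Z[i]$ and put $\varsigma(z)=\sigma(z)e^{-\pi|z|^2/2}\in\mathscr O_\pi$. Its zeros are the lattice points, they are simple, and $\varsigma(z)/z\to1$ at $0$. The quasi-periodicity of $\sigma$ reads
\begin{equation}\label{eq.quasi}
\tau_w^\pi\varsigma=\epsilon(w)\varsigma,\qquad w\in\Z[i],
\end{equation}
where $\epsilon=1$ on $2\Z[i]$ and $\epsilon=-1$ elsewhere. In particular $|\varsigma|$ is periodic.

\subsection{The projection \texorpdfstring{$P_0$}{P0}}

Let $J:\mathscr L_{\pi/3}\to\ell^2(\Z^2)$ be the restriction map, which is bounded by \eqref{eq.mean}. We set $K_0=\Ran J$. Formula \eqref{eq.sampling} below is a case of the interpolation formula of \cite{SW}.

\begin{lemma}\label{lem.P0}
Let $k(z)=z^{-1}\varsigma(z)e^{-\pi|z|^2/3}$. Every $F\in\mathscr L_{\pi/3}$ satisfies
\begin{equation}\label{eq.sampling}
F=\sum_{w\in\Z[i]}F(w)\,\tau_w^{\pi/3}k .
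\end{equation}
The space $K_0$ is closed. Its projection $P_0$ is $24\Z^2$-periodic and exponentially localized, and $|\Ch(P_0)|=1$.
\end{lemma}

\begin{proof}
Fix $z\notin\Z[i]$ and let $g=\tau_z^{2\pi/3}e^{-\pi|\cdot|^2/3}$, so that $g(z)=1$. The function
\[
\zeta\mapsto \frac{F(\zeta)g(\zeta)}{\varsigma(\zeta)(\zeta-z)}
\]
is meromorphic. Since $F$ is bounded, it has Gaussian decay on the squares $|\zeta|_\infty=n+1/2$. Its residues thus add up to zero:
\[
\frac{F(z)}{\varsigma(z)}=\sum_w\epsilon(w)\frac{F(w)g(w)}{z-w}.
\]
By \eqref{eq.quasi} this is \eqref{eq.sampling}. As $k$ has Gaussian decay, the Schur test gives $\|F\|\leq C\|JF\|$. Hence $K_0$ is closed and $0$ is isolated in the spectrum of $JJ^*$.

The kernel of $JJ^*$ is that of the Landau projection $\Pi$ onto $\mathscr L_{\pi/3}$, and $|\Pi(x,y)|=\frac13e^{-\pi|x-y|^2/6}$. The Combes--Thomas estimate shows that $P_0$ is exponentially localized. For $a\in24\Z[i]$, the phase in $\tau_a^{\pi/3}$ equals $1$ on the lattice, which gives the periodicity.

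It remains to compute the index. The operator $uJ-J\Pi u$ on $\mathscr L_{\pi/3}$ has the kernel $(u(x)-u(\zeta))\Pi(x,\zeta)$. It is compact, because the oscillation of $u$ on balls of fixed radius tends to zero at infinity. Thus $J^{-1}P_0uJ$ is a compact perturbation of $\Pi u$ on $\mathscr L_{\pi/3}$. In the basis of normalized monomials, the latter is a unilateral shift with positive weights tending to $1$. Its index is $-1$.
\end{proof}

We fix $\mu\in(0,1]$ such that $P_0\in\mathscr A_{\mu t}$.

\subsection{Passing from one scale to the next}

Let $G_j=2^j\Z[i]$ and $Z=1+2\Z[i]$. Note that $2^jZ\subset G_j\setminus G_{j+1}$. We denote by $K_j\subset\ell^2(G_j)$ the dilation of $K_0$ by $2^j$, and we define
\[
\mathcal K_j:=K_j\oplus\ell^2(Z\cup2Z\cup\dots\cup2^{j-1}Z)\subset\ell^2(\Z^2),\qquad\mathcal K_0=K_0 .
\]
We call $N$ a \emph{shear} if there is a set of sites, the sources, such that $N(x,y)\neq0$ only when $y$ is a source and $x$ is not. Then $N^2=0$ and $(1+N)^{-1}=1-N$.

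\begin{proposition}\label{prop.step}
There is an operator $U=(1+N^+)\,\mathsf h\,(1+N^-)$ such that $U\mathcal K_1=\mathcal K_0$. Its three factors are $24\Z^2$-periodic, $\mathsf h$ is diagonal and invertible, and $N^\pm$ are shears with periodic sets of sources and
\begin{equation}\label{eq.gauss}
|N^\pm(x,y)|\leq Ce^{-c|x-y|^2}.
\end{equation}
\end{proposition}

\begin{proof}
Consider
\[
h(z)=e^{i\pi\Im z/4}\,\varsigma\Big(\frac{z-1}2\Big)\in\mathscr O_{\pi/4},
\qquad
\phi(z)=\frac2z\,\varsigma\Big(\frac z2\Big)e^{-\pi|z|^2/24}\in\mathscr L_{\pi/3}.
\]
The modulus of $h$ is $G_1$-periodic, and $h$ has simple zeros exactly on $Z$. For $y\in Z$, the function $\phi_y=\tau_y^{\pi/3}\phi$ equals $1$ at $y$ and vanishes on the rest of $Z$. We claim that
\begin{equation}\label{eq.split}
(F_1,\xi)\mapsto F=hF_1+\sum_{y\in Z}\xi_y\phi_y
\end{equation}
maps $\mathscr L_{\pi/12}\oplus\ell^2(Z)$ onto $\mathscr L_{\pi/3}$. It maps into this space because $\frac14+\frac1{12}=\frac13$. Given $F$, we take $\xi=F|_Z$ and $F_1=(F-\sum\xi_y\phi_y)/h\in\mathscr O_{\pi/12}$. This function is square integrable outside the discs of radius $1/4$ centered on $Z$, and also on their union by \eqref{eq.mean}. The claim follows.

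Since $\mathscr L_{\pi/12}$ is the dilation of $\mathscr L_{\pi/3}$ by $2$, the elements of $\mathcal K_1$ are the pairs $(F_1|_{G_1},\xi)$. We let $\mathsf h$ be multiplication by $h$ outside $Z$ and by $1$ on $Z$, and we set
\[
\begin{aligned}
N^-(x,y)&=e^{i\pi\Im(\bar yx)/12}\,k\big((x-y)/2\big)&&\text{for }y\in G_1,\ x\notin G_1\cup Z,\\
N^+(x,y)&=e^{i\pi\Im(\bar yx)/3}\,\phi(x-y)&&\text{for }y\in Z,\ x\notin Z,
\end{aligned}
\]
all other entries being zero. By \eqref{eq.sampling}, $1+N^-$ maps $(F_1|_{G_1},\xi)$ to the sequence equal to $F_1$ outside $Z$ and to $\xi$ on $Z$. The other two factors then produce the restriction of \eqref{eq.split} to the lattice. The periodicity and \eqref{eq.gauss} follow from these formulas and \eqref{eq.quasi}.
\end{proof}

Let $U_j$ act on $\ell^2(G_j)$ as the dilation of $U$, and as the identity on the other sites. Then $U_j\mathcal K_{j+1}=\mathcal K_j$.

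\subsection{The truncated transformations}

Let $p\in\{0,2\}$ and let $M$ be a large integer. We put
\[
\omega_p(t)=\frac{\mu t}{\log^p(9+t)},\qquad\alpha_j=\frac{2^j}{(1+j)^p}.
\]
The weight $\omega_p$ is increasing. It is subadditive because $\omega_p(t)/t$ is non-increasing. We define $V_j$ like $U_j$, after deleting the entries of $N^\pm$ with $|x-y|_\infty>\lceil M\alpha_j\rceil$. A truncated shear is a shear, so $V_j$ and $V_j^{-1}$ have finite range. Let $P_n$ be the projection onto $V_0\cdots V_{n-1}\mathcal K_n$. It has period $24\cdot2^n$.

In the rest of the paper, constants are independent of $j$, $n$ and $M$, unless they carry the index $M$.

\begin{proposition}\label{prop.trunc}
For large $M$ the sequence $P_n$ converges in $\mathscr A_{\omega_p}$. Moreover, $\sup_n\|P_n-P_0\|_{\omega_p}\to0$ as $M\to\infty$.
\end{proposition}

\begin{proof}
For $z\in\Z^2$ we have $\omega_p(2^j|z|)\leq C\alpha_j|z|$, hence
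\[
\omega_p(2^j|z|)-c|z|^2\leq C'\alpha_j^2-c|z|^2/2 .
\]
Since $\alpha_j$ is bounded below, \eqref{eq.gauss} implies
\[
\|U_j^{-1}\|_{\omega_p}+\|V_j\|_{\omega_p}\leq e^{C\alpha_j^2},\qquad
\|V_j-U_j\|_{\omega_p}\leq e^{(C-cM^2)\alpha_j^2}.
\]
Let $S_0=1$ and $S_n=V_0\cdots V_{n-1}U_{n-1}^{-1}\cdots U_0^{-1}$, so that $\Ran P_n=S_nK_0$. We have
\[
S_{n+1}-S_n=V_0\cdots V_{n-1}(V_n-U_n)U_n^{-1}\cdots U_0^{-1}.
\]
As $\sum_{j\leq n}\alpha_j^2\leq C\alpha_n^2$, this difference has norm at most $e^{(C-cM^2)\alpha_n^2}$. Thus $S_n$ converges, and $\sup_n\|S_n-1\|_{\omega_p}\to0$ as $M\to\infty$. We conclude by applying \eqref{eq.KS} to $E=S_nP_0S_n^{-1}$, with Neumann series for the two inverses.
\end{proof}

\section{The networks without interaction}\label{sec.free}

We now work on $\T_L$ with $L=24\cdot2^n$. All operators are periodized, and we keep the superscript $L$ only on the projections $P_n$. Distances are taken on the torus.

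Let $\Pi_n$ be the projection onto $\mathcal K_n$ and $V=V_0\cdots V_{n-1}$. The idempotent $E=V\Pi_nV^{-1}$ satisfies $EP_n=P_n$ and $P_nE=E$, and these identities survive periodization. The Slater determinant of $\Ran P_n^L$ is therefore proportional to
\begin{equation}\label{eq.Omega}
\Omega_n=\Gamma(V_0)\cdots\Gamma(V_{n-1})\,\Xi_n,
\end{equation}
where $\Xi_n$ is the Slater determinant of $\Ran\Pi_n$. The vector $\Xi_n$ is the product of a state of the $24^2$ modes of $G_n$ and of filled or empty sites.

\subsection{Drawing a network on the lattice}

Suppose that a network has two-dimensional edges. Place its tensors at lattice sites, with the open edge of each physical mode at its own site, and draw each inner edge as a lattice path. If at most $w$ strands pass along each bond, then contracting everything located at the same site produces a PEPS with $D\leq2^w$.

Let $q_j\geq1$ be integers such that
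\begin{equation}\label{eq.budget}
\Sigma:=\sum_{j\geq0}q_j2^{-j}<\infty,
\end{equation}
and let $a_{j,i}$, $1\leq i\leq q_j$, be the offsets given by Lemma \ref{lem.pack}. The lines $x_1\in a_{j,i}+2^j\Z$ and $x_2\in a_{j,i}+2^j\Z$ are the vertical and horizontal \emph{tracks} of level $j$ and number $i$. Tracks with different labels are regarded as distinct, even if they coincide. Each bond lies on at most $1+\Sigma$ tracks.

The \emph{cell} of $x\in G_j$ is $x+[0,2^j)^2$. It is crossed by $q_j$ tracks of level $j$ in each direction. Its \emph{base point} is the crossing of the two tracks with number $1$.

An operator on the modes of $G_j$ is called \emph{admissible at level $j$} if it is the contraction of a network with two-dimensional edges, drawn along the tracks of level $j$, such that:
\begin{itemize}
\item each bond of each track carries a bounded number of strands, uniformly in $j$ and $n$;
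\item the input and output edges of each mode are at the base point of its cell.
\end{itemize}
A product of boundedly many admissible operators is admissible. So is $\Gamma(T)$ for diagonal $T$.

\begin{lemma}\label{lem.stack}
Assume \eqref{eq.budget}, and let $\mathcal V_j$ be admissible at level $j$ for $j<n$. Then $\mathcal V_0\cdots\mathcal V_{n-1}\Xi_n$ is a PEPS with bond dimension bounded uniformly in $n$.
\end{lemma}

\begin{proof}
For $j\leq n-2$ and $x\in G_{j+1}$, we join the output of $\mathcal V_{j+1}$ to the input of $\mathcal V_j$. The path follows the horizontal track of the first base point and then the vertical track of the second. It stays in the cell of level $j+1$, so each track receives boundedly many new strands per bond.

A mode of $G_j\setminus G_{j+1}$ is created, filled or empty, at its base point of level $j$. The state of the modes of $G_n$ is one tensor, whose $24^2$ edges are drawn along arbitrary simple paths. At level $0$ each cell is a single site, so the outputs are in the right place. Each bond carries at most $C(1+\Sigma)+24^2$ strands.
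\end{proof}

\begin{lemma}\label{lem.crossbar}
Let $N$ be a shear on $G_j$ whose entries vanish for $|x-y|_\infty>\ell\,2^j$, where $1\leq\ell\leq q_j$. Then $\Gamma(1+N)$ is admissible at level $j$.
\end{lemma}

\begin{proof}
Since $1+N=e^N$, we have
\[
\Gamma(1+N)=e^{\dd\Gamma(N)}=\prod_{x,y}\big(1+N(x,y)c_x^*c_y\big),
\]
a product of commuting two-mode gates. We represent each mode by a line which passes through the gates acting on it. The order of the gates along each line may be chosen freely. Indeed, after expanding the product, a term which acts twice on the same line contains $c_y^2$ or $(c_x^*)^2$ and vanishes. The other terms do not depend on the order.

Number the columns and rows of cells consecutively. The line of a source in column $a$ uses the horizontal track with number $1+(a\bmod\ell)$. It runs along this track through all cells at most $\ell$ steps away, and returns to its base point. The line of any other mode, in row $b$, does the same on the vertical track with number $1+(b\bmod\ell)$. Each piece of track is used by boundedly many lines. If $N(x,y)\neq0$, the lines of $x$ and $y$ cross in the cell of $(x_1,y_2)$, and we put the gate at this crossing.
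\end{proof}

\subsection{Proof of Theorem \ref{thm.free}}

Take $p=2$ and $q_j=\lceil M2^j(1+j)^{-2}\rceil$, which satisfies \eqref{eq.budget}. By Lemmas \ref{lem.crossbar} and \ref{lem.stack}, the vectors \eqref{eq.Omega} are PEPS of bounded bond dimension.

Let $P\in\mathscr A_{\omega_2}$ be the limit in Proposition \ref{prop.trunc}. For large $M$ we have $\|P-P_0\|<1/3$, so $\Ch(P)=\Ch(P_0)$. The uniform decay of the kernels implies $P_n^L(x,y)\to P(x,y)$ for all $x,y$. By Wick's rule, the states of $\Omega_n$ converge to the Fermi state of $P$. \qed

\section{The networks with interaction}\label{sec.int}

In this section $p=0$, so the projections $P_n$ are exponentially localized, uniformly in $n$. We use three sequences:
\[
m_j=M2^j,\qquad\ell_j=\lceil M2^j(1+j)^{-2}\rceil,\qquad d_j=(1+j)^4 .
\]

Let $N$ be one of the two shears in $V_j$. Its range is $m_j$ cells. Before periodization we split $N=N'+N''$, where $N'$ contains the entries of range at most $\ell_j$ cells. We partition $G_j\subset\T_L$ into rectangular blocks $B$ with between $m_j$ and $2m_j$ points on each side. If the torus is too small for this, we take a single block. With $Y_B=\dd\Gamma(N''\1_B)$, we have
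\[
\Gamma(1+N)=\Gamma(1+N')\prod_Be^{Y_B},
\]
and all the factors commute. Let $e_d(\zeta)=\sum_{k\leq d}\zeta^k/k!$. We define $\mathcal V_j$ from $\Gamma(V_j)$ by making, for both shears, the replacement
\begin{equation}\label{eq.replace}
\Gamma(1+N)\ \longrightarrow\ \Gamma(1+N')\prod_Be_{d_j}(Y_B).
\end{equation}
The state of Theorem \ref{thm.main} will be
\[
\Psi_n:=\mathcal V_0\cdots\mathcal V_{n-1}\,\Xi_n .
\]

\subsection{The bond dimension}

\begin{proposition}\label{prop.peps}
For fixed $M$, the vectors $\Psi_n$ are PEPS of bounded bond dimension.
\end{proposition}

\begin{proof}
By factorizing the polynomial $e_{d_j}$, we write $e_{d_j}(Y_B)$ as a product of $d_j$ operators $1+\zeta Y_B$ with $\zeta\in\C$. We first give a network for one of them. Positions are measured in units of $2^j$.

\medskip
\noindent\textbf{One factor.}
Let $B^+$ be the set of points of the torus within sup-distance $m_j$ of $B$. It is a product of two arcs with at most $4m_j$ points each. Its points can be coded by their offsets in these arcs, using $O(\log m_j)$ bits. Fix $y_B\in B$. By periodicity we can write
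\[
N''(x,y)=\mathsf n(x-y,\ y\bmod24).
\]
If $y\in B$ and this entry is not zero, then $x$ and $y_B+x-y$ belong to $B^+$.

We use a register of $O(\log m_j)$ bits, each carried by an even two-dimensional edge. Its legal values are one blank value and the codes of the quadruples $(x,y,z,\varrho)$ such that
\[
y\in B,\qquad x,z\in B^+,\qquad x\neq y,\qquad z=y_B+x-y,\qquad\varrho=y\bmod24 .
\]
Legality is checked by a bounded number of additions, comparisons and modular reductions of integers of size $O(m_j)$. This takes a Boolean circuit of size polynomial in $\log m_j$. Each gate of the circuit, including fan-out, is a tensor with entries $0$ or $1$ and at most three edges. We put this circuit in the cell of $y_B$, and give weight zero to illegal values.

We copy the register along a path of adjacent cells which visits each point of $B^+$ once. In the cell of $w$, a circuit of size $O(\log m_j)$ computes three flags, indicating whether $x=w$, $y=w$ or $z=w$. All flags vanish for the blank value. The third flag multiplies the amplitude by $\zeta\,\mathsf n(w-y_B,\varrho)$, which is a tensor with boundedly many edges. The first two flags apply $c_w^*$ and $c_w$, respectively. These two odd operators are joined by one fermionic edge along the same path, occupied between the two flagged cells. One more bit records which of them comes first, and fixes the sign so that their product is $c_x^*c_y$.

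The contraction sums over the legal values of the register. The blank value contributes $1$, and the others contribute $\zeta Y_B$.

\medskip
\noindent\textbf{All factors.}
Each cell belongs to boundedly many sets $B^+$. We compose the above networks by joining the output of each mode to its next input. Thus $\prod_Be_{d_j}(Y_B)$ is a network of bounded degree, whose edges join equal or adjacent cells. It has at most $C_M(1+j)^{k_0}$ tensors per cell, for a fixed integer $k_0$. We choose
\[
q_j=\ell_j+\lceil C_M(1+j)^{k_0}\rceil,
\]
which satisfies \eqref{eq.budget}.

Put the $i$-th tensor of each cell at the crossing of the two tracks with number $i$. Draw each edge along the horizontal track of one endpoint and the vertical track of the other. A piece of a track with number $i$ is then used only by the $i$-th tensors of nearby cells. The two open edges of each cell are led to the base point in the same way. The product is therefore admissible. So is $\Gamma(1+N')$, by Lemma \ref{lem.crossbar}, and Lemma \ref{lem.stack} applies.
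\end{proof}

\subsection{Comparison with the free state}

We expand operators in the ordered monomials $\eta_S$ of the Majorana operators $c_x+c_x^*$ and $i(c_x^*-c_x)$, where $S\subset\T_L\times\{1,2\}$. The diameter of $S$ refers to the underlying sites. For $O=\sum_So_S\eta_S$, $a\in[0,2]$ and $x\in\T_L$, we set
\begin{equation}\label{eq.norms}
\begin{split}
\|O\|_{a,x}&=\sum_S|o_S|\,e^{a|S|+\mu\diam(S\cup\{x\})},\\
\|O\|_{\mathrm{int}}&=\sup_{v\in\T_L\times\{1,2\}}\ \sum_{S\ni v}|o_S|\,e^{2|S|+\mu\diam S}.
\end{split}
\end{equation}
The first norm is submultiplicative and invariant under adjoints.

\begin{lemma}\label{lem.W}
We have $\Psi_n=e^{W_1}\cdots e^{W_{3n}}\Omega_n$, where the $W_i$ conserve the particle number and
\[
\delta_M:=\sup_n\sum_{i=1}^{3n}2^i\|W_i\|_{\mathrm{int}}\longrightarrow0\qquad\text{as }M\to\infty .
\]
\end{lemma}

\begin{proof}
For $d\geq1$ and $|\zeta|\leq1/2$ we have $|e^{-\zeta}e_d(\zeta)-1|\leq e^{1/2}(e^{1/2}-3/2)<1/2$. By Cauchy's estimates,
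\[
f_d(\zeta):=\log\big(e^{-\zeta}e_d(\zeta)\big)=\sum_{k>d}f_{d,k}\zeta^k,\qquad|f_{d,k}|\leq2^k .
\]
The operators $Y_B$ are nilpotent. Hence the replacement \eqref{eq.replace} multiplies $\Gamma(1+N)$ by $\exp\sum_Bf_{d_j}(Y_B)$.

Write $V_0\cdots V_{n-1}=T_1\cdots T_{3n}$, with three factors per level, and move all these exponentials to the left. We obtain the announced formula, with $W_i=0$ if $T_i$ is one of the diagonal factors. If $T_i=1+N$ belongs to level $j$, then $i\leq3(j+1)$ and
\[
W_i=\sum_Bf_{d_j}(\widehat Y_B),\qquad
\widehat Y_B=\dd\Gamma\big(\mathcal TN''\1_B\mathcal T^{-1}\big),\qquad\mathcal T=T_1\cdots T_{i-1}.
\]
The matrices $\mathcal T^{\pm1}$ have range at most $C\sum_{j'\leq j}m_{j'}2^{j'}\leq C'M4^j$. Thus $\widehat Y_B$ is supported in a set of diameter at most $CM4^j$, and each site belongs to boundedly many of these sets.

By \eqref{eq.gauss}, the row and column sums of $|\mathcal T^{\pm1}(x,y)|$ are at most $C^{j+1}$, and those of $|N''(x,y)|$ are at most $Ce^{-c\ell_j^2}$. The moduli of the Majorana coefficients of $\widehat Y_B$ therefore add up to at most $y_j:=C^{j+1}m_j^2e^{-c\ell_j^2}$. For large $M$ and all $j$, after decreasing $c$,
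\[
2e^4y_j\leq\exp\big(-cM^24^j/d_j\big)\leq\tfrac12 .
\]
Since $\widehat Y_B^k$ has degree at most $2k$, we conclude that
\[
\|W_i\|_{\mathrm{int}}\leq Ce^{CM4^j}\sum_{k>d_j}(2e^4y_j)^k\leq C\exp\big((CM-cM^2)4^j\big).
\]
We multiply by $2^i\leq8^{j+1}$ and sum over the levels.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

For $v=(x,\pm)$ we introduce the annihilators of $\Omega_n$,
\[
a_{x,+}=\sum_y(1-P_n^L)(x,y)\,c_y,\qquad a_{x,-}=\sum_y\overline{P_n^L(x,y)}\,c_y^* .
\]
Their common kernel is $\C\,\Omega_n$. With the projection $\mathsf P=(1-P_n^L)\oplus\overline{P_n^L}$, they satisfy
\begin{equation}\label{eq.car}
\{a_v,a_w\}=0,\qquad\sum_w\mathsf P_{vw}a_w=a_v,\qquad\{a_v,a_w^*\}=\mathsf P_{vw}.
\end{equation}
Moreover $\|a_{x,\pm}\|_{2,x}\leq C$, by Proposition \ref{prop.trunc}. For $t\in[0,1]$ we define
\[
\mathcal W_t=e^{tW_1}\cdots e^{tW_{3n}},\qquad b_v=\mathcal W_t\,a_v\,\mathcal W_t^{-1},\qquad H(t)=\sum_vb_v^*b_v .
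\]
The Hamiltonian $H(t)$ is non-negative, conserves the particle number, and has kernel $\C\,\mathcal W_t\Omega_n$. In particular $\ker H(1)=\C\,\Psi_n$, while $H(0)=\dd\Gamma(1-2P_n^L)+\Tr P_n^L$.

\medskip
\noindent\textbf{Locality.}
We apply Lemma \ref{lem.comm} to the successive conjugations, with $\delta=2^{-i}$ for $tW_i$. The total loss in the index $a$ is less than $1$. For large $M$ we obtain
\begin{equation}\label{eq.ba}
\|b_{x,\pm}-a_{x,\pm}\|_{1,x}\leq C\Big(\prod_i\big(1+2^{i+2}\|W_i\|_{\mathrm{int}}\big)-1\Big)\leq C\delta_M .
\end{equation}
Hence $H(t)-H(0)=\sum_xO_x$ with $\|O_x\|_{1,x}\leq C\delta_M$. The difference $\dd\Gamma(1-2P_n^L)-\dd\Gamma(1-2P_0^L)$ has the same form, with $\delta_M$ replaced by
\[
\delta_M':=\sup_n\|P_n-P_0\|_{\mu t}.
\]

In the sum of these two differences we drop the constant, and we let $\Phi_L(I)$ collect the monomials whose set of underlying sites is exactly $I$. This decomposition commutes with adjoints and with global gauge transformations. Each $\Phi_L(I)$ is thus self-adjoint and conserves the particle number. If a monomial $\eta_S$ in $O_x$ involves the site $y$, then $\diam(S\cup\{x\})\geq|x-y|$. With $\mu_0=\mu/2$, this gives
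\[
\sum_{I\ni y}\|\Phi_L(I)\|e^{|I|+\mu_0\diam I}\leq C(\delta_M+\delta_M')\sum_xe^{-\mu|x-y|/2}\leq C'(\delta_M+\delta_M').
\]
For large $M$ we obtain (i), for all $t$.

\medskip
\noindent\textbf{The gap.}
As in \cite{Kn}, we square the Hamiltonian. Write $\{b_v,b_w^*\}=\mathsf P_{vw}+R_{vw}$. Odd monomials with disjoint supports anticommute. By \eqref{eq.ba}, if $v$ and $w$ sit at the sites $x$ and $y$, then
\[
\|R_{vw}\|\leq C\delta_Me^{-\mu|x-y|}.
\]
The Schur test bounds the norm of the operator-valued matrix $(R_{vw})$ by $C\delta_M$. The first two relations in \eqref{eq.car} are invariant under conjugation, so they also hold for the $b_v$. Therefore
\[
\begin{split}
H(t)^2&=\sum_{v,w}b_v^*\{b_v,b_w^*\}b_w-\sum_{v,w}b_v^*b_w^*b_vb_w\\
&=H(t)+\sum_{v,w}b_v^*R_{vw}b_w+\sum_{v,w}(b_vb_w)^*(b_vb_w)\ \geq\ (1-C\delta_M)H(t).
\end{split}
\]
Thus $H(t)$ has a gap of at least $1-C\delta_M$ above its one-dimensional kernel.

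We complete the path by interpolating linearly between $\dd\Gamma(1-2P_n^L)$ and $\dd\Gamma(1-2P_0^L)$. Along this segment, all one-particle energies have modulus at least $1-2\delta_M'$. The ground state is then unique, with at least this gap.

We now fix $M$ large in terms of $\varepsilon$, and take for $H_L$ the operator $H(1)$ minus the constants dropped above. Statements (i) and (ii) have been proved, and (iii) is Proposition \ref{prop.peps}. \qed

\appendix

\section{Two technical lemmas}

\begin{lemma}[Packing the tracks]\label{lem.pack}
Assume \eqref{eq.budget}. There are offsets $a_{j,i}\in\{0,\dots,2^j-1\}$, for $j\geq0$ and $1\leq i\leq q_j$, such that every integer lies in $a_{j,i}+2^j\Z$ for at most $1+\Sigma$ pairs $(j,i)$.
\end{lemma}

\begin{proof}
We choose the offsets one at a time, in order of increasing $j$. When $a_{j,i}$ is to be chosen, the number of earlier progressions containing a given integer is a $2^j$-periodic function with mean at most $\Sigma$. We take for $a_{j,i}$ a point where this function is minimal. Its value on the new progression becomes at most $1+\Sigma$, and it is unchanged elsewhere.
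\end{proof}

The second lemma is a standard Cauchy estimate for the norms \eqref{eq.norms}.

\begin{lemma}[Conjugation by a small interaction]\label{lem.comm}
Let $W$ be even, let $0<\delta\leq a\leq2$, and assume that $4\|W\|_{\mathrm{int}}\leq\delta$. Then, for every operator $O$,
\[
\|e^WOe^{-W}-O\|_{a-\delta,x}\leq4\delta^{-1}\|W\|_{\mathrm{int}}\|O\|_{a,x}.
\]
\end{lemma}

\begin{proof}
If $|S|$ is even, then $[\eta_S,\eta_{S'}]$ is either $0$ or $\pm2\eta_{S\triangle S'}$, and it vanishes when $S\cap S'=\emptyset$. When the two sets meet, we have
\[
\diam(S\cup S'\cup\{x\})\leq\diam S+\diam(S'\cup\{x\}).
\]
We sum first over a common element of $S$ and $S'$. For $0<\delta'\leq a'\leq2$ this gives
\[
\begin{split}
\|[W,O]\|_{a'-\delta',x}
&\leq2\|W\|_{\mathrm{int}}\sum_{S'}|S'|\,|o_{S'}|\,e^{(a'-\delta')|S'|+\mu\diam(S'\cup\{x\})}\\
&\leq\frac2{e\delta'}\|W\|_{\mathrm{int}}\|O\|_{a',x}.
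\end{split}
\]
We use this $k$ times with $\delta'=\delta/k$. Since $(k/e)^k\leq k!$, the $k$-th term of the commutator series of $e^WOe^{-W}$ has norm at most $(2\|W\|_{\mathrm{int}}/\delta)^k\|O\|_{a,x}$. It remains to sum over $k\geq1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} J.~E. Avron, R.~Seiler, and B.~Simon.
Charge deficiency, charge transport and comparison of dimensions.
\emph{Comm. Math. Phys.}, 159:399--422, 1994.

\bibitem{BCLRS} J.-M. Barbaroux, H.~D. Cornean, L.~Le~Treust, N.~Raymond, and E.~Stockmeyer.
Green's functions for magnetic Dirac operators and bulk-edge correspondence.
arXiv:2509.17151, 2025.

\bibitem{BKE} T.~Barthel, M.~Kliesch, and J.~Eisert.
Real-space renormalization yields finite correlations.
\emph{Phys. Rev. Lett.}, 105:010502, 2010.

\bibitem{BWHV} N.~Bultinck, D.~J. Williamson, J.~Haegeman, and F.~Verstraete.
Fermionic projected entangled-pair states and topological phases.
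\emph{J. Phys. A}, 51:025202, 2018.

\bibitem{CMST} L.~Chen, T.~Mazaheri, A.~Seidel, and X.~Tang.
The impossibility of exactly flat non-trivial Chern bands in strictly local periodic tight binding models.
\emph{J. Phys. A}, 47:152001, 2014.

\bibitem{CPSV} J.~I. Cirac, D.~P\'erez-Garc\'ia, N.~Schuch, and F.~Verstraete.
Matrix product states and projected entangled pair states: concepts, symmetries, theorems.
\emph{Rev. Mod. Phys.}, 93:045003, 2021.

\bibitem{CT} J.-M. Combes and L.~Thomas.
Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators.
\emph{Comm. Math. Phys.}, 34:251--270, 1973.

\bibitem{DR} J.~Dubail and N.~Read.
Tensor network trial states for chiral topological phases in two dimensions and a no-go theorem in any dimension.
\emph{Phys. Rev. B}, 92:205307, 2015.

\bibitem{EGS} A.~Elgart, G.~M. Graf, and J.~H. Schenker.
Equality of the bulk and edge Hall conductances in a mobility gap.
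\emph{Comm. Math. Phys.}, 259:185--221, 2005.

\bibitem{EW} G.~Evenbly and S.~R. White.
Entanglement renormalization and wavelets.
\emph{Phys. Rev. Lett.}, 116:140403, 2016.

\bibitem{HK} M.~B. Hastings and T.~Koma.
Spectral gap and exponential decay of correlations.
\emph{Comm. Math. Phys.}, 265:781--804, 2006.

\bibitem{KM} E.~Kapit and E.~Mueller.
Exact parent Hamiltonian for the quantum Hall states in a lattice.
\emph{Phys. Rev. Lett.}, 105:215303, 2010.

\bibitem{KF} A.~Kapustin and L.~Fidkowski.
Local commuting projector Hamiltonians and the quantum Hall effect.
\emph{Comm. Math. Phys.}, 373:763--769, 2020.

\bibitem{Kit} A.~Kitaev.
Anyons in an exactly solved model and beyond.
\emph{Ann. Physics}, 321:2--111, 2006.

\bibitem{Kn} S.~Knabe.
Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets.
\emph{J. Stat. Phys.}, 52:627--638, 1988.

\bibitem{LLMS} X.~Li, T.-C. Lin, J.~McGreevy, and B.~Shi.
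Strict area law entanglement versus chirality.
arXiv:2408.10306, 2024.

\bibitem{LM} Z.~Li and R.~S.~K. Mong.
Entanglement renormalization for chiral topological phases.
\emph{Phys. Rev. B}, 99:241105, 2019.

\bibitem{PCS} D.~Poilblanc, J.~I. Cirac, and N.~Schuch.
Chiral topological spin liquids with projected entangled pair states.
\emph{Phys. Rev. B}, 91:224431, 2015.

\bibitem{Read} N.~Read.
Compactly supported Wannier functions and algebraic $K$-theory.
\emph{Phys. Rev. B}, 95:115309, 2017.

\bibitem{SW} K.~Seip and R.~Wallst\'en.
Density theorems for sampling and interpolation in the Bargmann--Fock space II.
\emph{J. Reine Angew. Math.}, 429:107--113, 1992.

\bibitem{Sw} W.~Sweldens.
The lifting scheme: a custom-design construction of biorthogonal wavelets.
\emph{Appl. Comput. Harmon. Anal.}, 3:186--200, 1996.

\bibitem{SM} B.~Swingle and J.~McGreevy.
Renormalization group constructions of topological quantum liquids and beyond.
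\emph{Phys. Rev. B}, 93:045127, 2016.

\bibitem{WTSC} T.~B. Wahl, H.-H. Tu, N.~Schuch, and J.~I. Cirac.
Projected entangled-pair states can describe chiral topological states.
\emph{Phys. Rev. Lett.}, 111:236805, 2013.

\bibitem{YWTSC} S.~Yang, T.~B. Wahl, H.-H. Tu, N.~Schuch, and J.~I. Cirac.
Chiral projected entangled-pair state with topological order.
\emph{Phys. Rev. Lett.}, 114:106803, 2015.

\end{thebibliography}

\end{document}
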